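\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\inner}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The attenuated ray transform with conjugate points]{The attenuated ray transform in non-trapping geometries with conjugate points}
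\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the attenuated geodesic ray transform is injective, with a Lipschitz stability estimate, for an open and dense set of smooth non-trapping metrics with strictly convex boundary in dimension $n \geq 3$. The geometric hypothesis is explicit and puts no bound on the number or the order of conjugate points. Injectivity holds for all connections and Higgs fields and, up to the natural gauge, for tensors of every order. We also obtain a support theorem for metrics that are not real-analytic.
\end{abstract}

\maketitle

\section{Introduction}

\noindent {\bf Background.} Let $(M,g)$ be a compact connected Riemannian manifold with boundary, of dimension $n \geq 2$. The geodesic ray transform with constant attenuation $-\sigma$ sends a function $f$ to the integrals
\[ I_\sigma f(\gamma) = \int_0^{\tau(\gamma)} e^{-\sigma t} f(\gamma(t)) \, \dd t \]
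over the geodesics joining boundary points. The Calder\'on problem in admissible geometries, which are conformal to subdomains of $\R \times M$ with $M$ simple, reduces to the inversion of this operator \cite{DKSU}. Caro and Salo \cite{CS} made the reduction quantitative. The geometric input in their proof is a stability estimate for $I_\sigma$, which they establish for simple $M$ and small $|\sigma|$. It was shown in \cite{DKLS} that, as far as uniqueness is concerned, simplicity can be replaced by injectivity of $I_0$. (The recent preprint \cite{OA} treats uniqueness in the smooth anisotropic Calder\'on problem by a method that does not pass through ray transforms.)

Recall that $M$ is \emph{non-trapping} if every geodesic reaches $\partial M$ in finite time. It is \emph{simple} if, in addition, $\partial M$ is strictly convex and there are no conjugate points. Once conjugate points are allowed, three questions arise:
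\begin{enumerate}
\item[1.] {\bf Injectivity:} is the transform injective on a non-trapping manifold with strictly convex boundary?
\item[2.] {\bf Stability:} is its inverse bounded between Sobolev spaces?
\item[3.] {\bf Support:} if it vanishes on an open family of geodesics, does $f$ vanish on these geodesics?
\end{enumerate}
The first one is a well known open problem already for $\sigma = 0$, see \cite[Section 11]{PSU14}. In this paper we answer all three for generic smooth metrics in dimension $n \geq 3$.

\vspace{8pt}

\noindent {\bf Connections, Higgs fields and tensors.} We will work with a more general transform. Let $\G = \G(M)$ be the $(2n-2)$-dimensional manifold of unit speed geodesics $\gamma : [0,\tau(\gamma)] \to M$ that meet $\partial M$ exactly at their endpoints, and do so transversally. Let $A$ be a smooth $1$-form and $\Phi$ a smooth function on $M$, both with values in $\C^{\ell \times \ell}$. A function $f : SM \to \C^\ell$ has \emph{degree $m$} if it is the restriction to unit vectors of a polynomial of degree at most $m$ in $v \in T_xM$, with coefficients smooth in $x$. We set
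\[ I_{A,\Phi} f(\gamma) = \int_0^{\tau(\gamma)} \W(\gamma,t) f(\gamma(t),\dot\gamma(t)) \, \dd t, \qquad \gamma \in \G, \]
where $\partial_t \W = \W (A(\dot\gamma) + \Phi)$ and $\W(\gamma,0) = \mathrm{Id}$. If $X$ is the geodesic vector field and $p$ has degree $m-1$ and vanishes over $\partial M$, then $(X + A + \Phi)p$ lies in the kernel. The problem is to show that there is nothing else.

On simple manifolds, injectivity of $I_0$ goes back to Mukhometov, see \cite{Sh}. On simple surfaces, attenuations, tensors and connections were treated in \cite{SaU}, \cite{PSU13}, \cite{PSU12}, \cite{PS}, and generic simple manifolds were considered in \cite{FSU}, \cite{Zh}. For $n \geq 3$, the method of \cite{UV} applies when $M$ carries a strictly convex function, and it was extended to all pairs $(A,\Phi)$ in \cite{PSUZ}. Such a function is compatible with conjugate points, but it need not exist even if $M$ is simple \cite{Am}, \cite{La}.

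Less is known when there are conjugate points and no convex function. The generic results in \cite{SU08}, \cite{FSU} assume that every covector is conormal to some geodesic which is free of conjugate points. The microlocal effect of conjugate points was described in \cite{SU12}, \cite{MSU}, \cite{HU}. They destroy stability in dimension two, while for $n \geq 3$ nondegeneracy conditions give estimates modulo a finite dimensional kernel. Support theorems for general open families of geodesics have relied on real-analyticity \cite{BQ}, \cite{Kr}, \cite{MST}, and they fail for general smooth weights \cite{Bo}.

\vspace{8pt}

\noindent {\bf Main results.} Let $x \in M$ and let $\nu \in T_xM$ be a unit vector. The geodesics $\gamma_{x,v}$ issuing from $x$ with unit velocity $v \perp \nu$ form a fan. Let $J_{v,\nu}$ be the Jacobi field along $\gamma_{x,v}$ with $J_{v,\nu}(0) = 0$ and $J_{v,\nu}'(0) = \nu$. We say that $v$ \emph{refocuses} if $J_{v,\nu}(t) = 0$ for some $t \neq 0$. The fan is called \emph{focusing} if the set of refocusing $v$ has nonempty interior in the unit sphere of $\nu^\perp$.

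On a surface, having no focusing fans is the same as having no conjugate points. In higher dimensions it is a much weaker condition, since it only forbids one fixed vector $\nu$ from lying in the kernel of $d\exp_x$ along an $(n-2)$-parameter family of geodesics.

\begin{theorem} \label{th:inj} \sl
Let $(M,g)$ be non-trapping with strictly convex boundary and without focusing fans. Let $A$, $\Phi$ and $m \geq 0$ be arbitrary. If $f$ has degree $m$ and $I_{A,\Phi} f = 0$, then $f = (X + A + \Phi)p$ for some $p$ of degree $m-1$ that vanishes over $\partial M$. In particular $f = 0$ if $m = 0$.
\end{theorem}

\begin{theorem} \label{th:gen} \sl
Let $n \geq 3$. In the set of smooth non-trapping metrics on $M$ with strictly convex boundary, endowed with the $C^\infty$ topology, the metrics without focusing fans contain an open and dense subset.
\end{theorem}

Thus a single open and dense set of metrics serves for all $A$, $\Phi$ and $m$. To state the stability estimate, we place $M$ in the interior of a slightly larger non-trapping manifold $N$ with strictly convex boundary, in such a way that geodesics leaving $M$ do not return to it. We extend $A$ and $\Phi$ smoothly and take the transform over $\G(N)$. For $f$ supported in $M$ it is supported in a fixed compact subset of $\G(N)$.

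\begin{theorem} \label{th:stab} \sl
Let $(M,g)$ be as in Theorem \ref{th:inj} and let $s \in \R$. Then
\[ \norm{f}_{H^s(N)} \lesssim \norm{I_{A,\Phi} f}_{H^{s+1/2}(\G(N))} \lesssim \norm{f}_{H^s(N)} \]
for all $f \in H^s(N;\C^\ell)$ supported in $M$. The implicit constants are locally uniform in $(A,\Phi)$. In particular, for $I_\sigma$ they are uniform when $\sigma$ ranges over any bounded set.
\end{theorem}

We next state the support theorem. Here the manifold may have trapped geodesics, and its boundary need not be convex.

\begin{theorem} \label{th:supp} \sl
Let $(M,g)$ be a compact manifold with boundary and without focusing fans, let $\OO \subset \G$ be open and connected, and let $f \in C^\infty_0(M^\mathrm{int};\C^\ell)$. Assume that $I_{A,\Phi} f$ vanishes on the geodesics in $\OO$ and on their reversals. If one geodesic in $\OO$ misses $\supp f$, then all of them do.
\end{theorem}

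Theorem \ref{th:inj} also shows that a pair $(A,\Phi)$ is determined up to gauge by its non-Abelian ray transform (Corollary \ref{cor:nonab}).

The proofs have a local part and a global part. The local part is a unique continuation principle for the transport equation, across a hypersurface that is strictly convex in one tangent direction only. It uses the fact that the coefficients, although merely smooth in $x$, are polynomials in $v$. By means of weighted $L^2$ estimates we extend the solution holomorphically in $v$, first near the tangent direction and then along whole complex lines, and we apply Liouville's theorem. The global part takes place in $\G$. A conormal to the boundary of the set of geodesics where the conclusion is already known is a Jacobi field, and the local principle applies unless two zeros of this field obstruct it at the same time. We take a boundary point with as few obstructing zeros as possible and rotate the geodesic about one of them. The other zeros are forced to persist, and this produces a focusing fan.

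We do not settle the injectivity problem for every non-trapping metric. Focusing fans do occur, for instance in products having a surface with conjugate points as a factor, and the global argument stops at them.

Complex velocities are a familiar tool in dimension two \cite{No}, \cite{SaU}, and the structure in Section \ref{sec:complex} is a relative of the transport twistor space \cite{BP} and of the blow-up of $\R^n$ in $\C^n$ studied in \cite{EG}. The $L^2$ argument follows H\"ormander \cite{Ho65} and Andreotti and Vesentini \cite{AV}. Lemma \ref{lem:lines} plays the role that Kashiwara's watermelon theorem has in the analytic theory, and the rotation argument is modelled on the invariance of normal sets under Hamilton flows; see \cite[Sections 8.5 and 9.6]{Ho}. Deforming a geodesic until it touches the support is the scheme of \cite{BQ}, and the perturbations used for Theorem \ref{th:gen} are in the spirit of \cite{KT}.

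The paper is organized in the following way. Section \ref{sec:transport} reduces the problem to a transport equation with polynomial coefficients. Section \ref{sec:complex} contains the $L^2$ theory and Section \ref{sec:local} the local principle. Theorems \ref{th:inj} and \ref{th:supp} are proved in Section \ref{sec:global}, Theorem \ref{th:gen} in Section \ref{sec:generic} and Theorem \ref{th:stab} in Section \ref{sec:stability}.

\vspace{8pt}

\noindent {\bf Notation.} The following conventions are in force:
\begin{itemize}
\item $M^\mathrm{int}$ is the interior of $M$ and $SM$ is its unit sphere bundle.
\item A pair $(\gamma,t)$ with $\gamma \in \G$ and $0 < t < \tau(\gamma)$ is identified with $(\gamma(t),\dot\gamma(t))$. These pairs parametrize an open subset of $SM$.
\item In coordinates $X = v \cdot \partial_x - \Gamma(v,v) \cdot \partial_v$, where $\Gamma$ is the symmetric bilinear map given by the Christoffel symbols.
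\item For $v \in \C^n$ we write $v' = (0,v_2,\dots,v_n)$ and $v'' = (0,0,v_3,\dots,v_n)$. On a vector field along a geodesic, a prime denotes the covariant derivative.
\end{itemize}

\section{From the boundary to a transport equation} \label{sec:transport}

The aim of this section is to restate the problem on the tangent bundle, where all the coefficients become polynomials in the velocity.

Fix integers $m_1,\dots,m_d$. A function $u = (u_1,\dots,u_d)$ on a conic open subset of $TM \setminus 0$ is \emph{homogeneous} if $u_i(x,sv) = s^{m_i}u_i(x,v)$ for $s > 0$. It is a \emph{polynomial} if each $u_i$ is a homogeneous polynomial of degree $m_i$ in $v$, with coefficients smooth in $x$. Polynomials of negative degree are zero. A smooth homogeneous function is a polynomial near a point if and only if all its $v$-derivatives of some fixed order vanish near that point. We study the equation
\begin{equation} \label{eq:transport}
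(X + \A)u = f,
\end{equation}
where $\A_{ij}$ and $f_i$ are homogeneous polynomials in $v$ of degrees $m_i - m_j + 1$ and $m_i + 1$, smooth in $x$. Solutions are always understood to be smooth and homogeneous.

The equation $(X + A + \Phi)u = f$, with $f$ of degree $m$, on an open subset of $SM$ invariant under $v \mapsto -v$, can be put in this form. Write $u = u^1 + u^2$ and $f = f^1 + f^2$, where $u^1, f^2$ have the parity of $m-1$ in $v$ and $u^2, f^1$ have the parity of $m$. Extend $u^1, u^2, f^1, f^2$ by homogeneity with degrees $m-1, m-2, m, m-1$. Since $X|v|_g = 0$, we get
\begin{equation} \label{eq:system}
(X + A)u^1 + |v|_g^2 \Phi u^2 = f^1, \qquad (X + A)u^2 + \Phi u^1 = f^2.
\end{equation}

We will use the following regularity result, see \cite{PSU12} and \cite[Section 5.3]{PSU23}. If $M$ is non-trapping with strictly convex boundary, $f \in C^\infty(SM;\C^\ell)$ and $I_{A,\Phi}f = 0$, then $(X + A + \Phi)u = f$ has a solution $u \in C^\infty(SM;\C^\ell)$ that vanishes over $\partial M$. Theorem \ref{th:inj} therefore amounts to saying that the corresponding solution of \eqref{eq:system} is a polynomial.

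\begin{proposition} \label{prop:boundary} \sl
Let $u$ solve \eqref{eq:transport} in $TM \setminus 0$ and vanish over $\partial M$. Then there is a polynomial $p$ such that $u - p$ vanishes to infinite order over $\partial M$.
\end{proposition}

\begin{proof}
Let $r$ be a boundary defining function. Suppose that $u - p = r^k w$ with $p$ a polynomial, $w$ smooth and $k \geq 1$; this holds for $k = 1$ and $p = 0$. Then
\[ f - (X + \A)p = r^{k-1}\big( k \, dr(v) w + r (X + \A)w \big). \]
Hence, for $x \in \partial M$, each component of $dr(v)w(x,v)$ is a polynomial in $v$. It vanishes on the hyperplane $dr(v) = 0$, so it is divisible by $dr(v)$. Thus $w$ agrees over $\partial M$ with a polynomial $p_k$, and $u - p - r^kp_k$ is divisible by $r^{k+1}$. Induction and Borel's lemma finish the proof.
\end{proof}

Polynomial solutions have an elementary continuation property.

\begin{lemma} \label{lem:poly} \sl
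(a) Two polynomial solutions of \eqref{eq:transport} over a connected open subset of $M^\mathrm{int}$ coincide if they agree on a nonempty open set of tangent vectors.

(b) Let $W \subset SM^\mathrm{int}$ be open and connected, let $u$ be a solution which is a polynomial near each point of $W$, and let $p$ be a polynomial solution defined over the base points of $W$. If $u = p$ on a nonempty open subset of $W$, then $u = p$ in $W$.
\end{lemma}

\begin{proof}
In (a), the difference $q$ vanishes over some open subset $B$ of the base, and $(X + \A)q = 0$. If $y$ lies in a geodesically convex ball that is contained in the domain and meets $B$, then $q(y,\cdot)$ vanishes on the open set of directions leading to $B$, so $q(y,\cdot) = 0$. A chain of such balls gives (a). In (b), the set of points of $W$ near which $u = p$ is open, and it is closed by (a).
\end{proof}

\section{Complex velocities} \label{sec:complex}

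In this section we complexify the velocity and prove an existence result for the overdetermined system obtained in this way. We work in the unit ball of $\R^n$, and $\norm{\Gamma}$ denotes the $C^1$ norm of $\Gamma$ there. Write $v = a + ib \in \C^n$. Fix a unit vector $e \in \R^n$, put $r_0 = 10^{-2}$ and define
\[ \varrho = |x|^2 + |a - e|^2 + |b|, \qquad Z = \{ (x,a,b) : b \neq 0, \ \varrho < r_0^2 \}. \]
Let $\B$ be the algebra of functions on $Z$ that depend smoothly on $(x,a,|b|,b/|b|)$ up to $|b| = 0$ and $\varrho = r_0^2$. Consider the vector fields
\begin{gather*}
H_w = w \cdot \partial_x - \Gamma(w,a) \cdot \partial_a - \Gamma(w,b) \cdot \partial_b, \qquad S = b \cdot \partial_a, \qquad E = b \cdot \partial_b, \\
L_0 = S + iE, \qquad L_1 = H_a + iH_b, \qquad L_{j+1} = |b|(\partial_{a_j} + i\partial_{b_j}), \quad 1 \leq j \leq n.
\end{gather*}
The fields $L_j$ preserve $\B$ and their divergences belong to $\B$. On functions holomorphic in $v$, the field $L_1$ acts as $v \cdot \partial_x - \Gamma(v,v) \cdot \partial_v$ and all the other $L_j$ act as zero.

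For constant $w$, both $S$ and $E$ commute with $H_w$. Moreover $L_0 v = 0$, $\bar L_0 v = 2b$, $L_0|b| = i|b|$ and $[E,S] = S$. It follows that
\begin{equation} \label{eq:comm}
[L_0,L_j] = 0, \qquad [L_0,\bar L_0] = i(L_0 + \bar L_0), \qquad [L_1,\bar L_0] = i(L_1 - \bar L_1).
\end{equation}
Since $\Gamma$ is symmetric, $[H_a,H_b]$ has no $\partial_x$ component, and its coefficients vanish at $b = 0$. Hence $[L_1,\bar L_1]$ is, in a unique way, a combination of the fields $L_l, \bar L_l$ with $l \geq 2$ and with coefficients in $\B$. The same is true of $[L_j,\bar L_j]$ and $[L_j,\bar L_0]$ for $j \geq 2$. Together with \eqref{eq:comm}, this fixes expansions
\[ [L_j,\bar L_k] = \sum_l (\alpha_{jk}^l L_l + \beta_{jk}^l \bar L_l), \qquad k \in \{0,j\}, \]
and we define the operators $\lambda_{jk} = L_j \bar L_k - \sum_l \beta_{jk}^l \bar L_l$. Explicitly, for $1 \leq j \leq n$,
\begin{equation} \label{eq:levi}
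\begin{aligned}
\lambda_{00} &= S^2 + E^2 - E, \\
\lambda_{10} &= L_1 \bar L_0 + i \bar L_1, \\
\lambda_{11} &= H_a^2 + H_b^2 + Y, \\
\lambda_{j+1,j+1} &= |b|^2 (\partial_{a_j}^2 + \partial_{b_j}^2), \\
\lambda_{j+1,0} &= |b| \sum_q b_q (\partial_{a_j} + i\partial_{b_j})(\partial_{a_q} - i\partial_{b_q}).
\end{aligned}
\end{equation}
Here $Y$ is a real vector field in the variables $(a,b)$, whose coefficients are $O(\norm{\Gamma}\,|b|)$ when $\norm{\Gamma} \leq 1$.

Let $\eps > 0$, and put $\eps_1 = 1$ and $\eps_j = \eps$ for $j \geq 2$. The system we want to solve is given by
\[ P_0 = L_0, \qquad P_1 = L_1 + \A(x,a+ib), \qquad P_j = \eps L_j \quad (j \geq 2). \]
For a $\C^d$-valued function $w$ and a tuple $\sigma = (\sigma_0,\dots,\sigma_{n+1})$ of such functions, set
\[ \PP w = (P_j w)_{j \geq 0}, \qquad D\sigma = (P_j \sigma_0 - P_0 \sigma_j)_{j \geq 1}. \]
Since $\A$ is holomorphic in $v$, \eqref{eq:comm} gives $D\PP = 0$. With a real function $\varphi \in C^\infty(Z)$ we associate the norm $\norm{\cdot}_\varphi$ of $L^2(Z, e^\varphi \dd x \, \dd a \, \dd b)$ and the pointwise quadratic form
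\[ Q_\varphi(\sigma) = \sum_{j \geq 1} \Big( \eps_j^2 (\lambda_{jj}\varphi) |\sigma_0|^2 + (\lambda_{00}\varphi) |\sigma_j|^2 - 2\eps_j \re \big( (\lambda_{j0}\varphi) \, \sigma_0 \cdot \bar\sigma_j \big) \Big). \]
The chain rule reads
\begin{equation} \label{eq:chain}
Q_{\theta \circ \varphi}(\sigma) = \theta'(\varphi) Q_\varphi(\sigma) + \theta''(\varphi) \sum_{j \geq 1} | \eps_j (L_j\varphi) \sigma_0 - (L_0\varphi) \sigma_j |^2,
\end{equation}
so the condition $Q_\varphi \geq 0$ is preserved by convex nondecreasing functions $\theta$.

\begin{lemma} \label{lem:basic} \sl
There is a constant $C_1$, depending on $\eps$, $\Gamma$ and $\A$ but not on $\varphi$, such that
\begin{align}
\int_Z Q_\varphi(\sigma) e^\varphi &\leq C_1 \big( \norm{\PP^* \sigma}_\varphi^2 + \norm{D\sigma}_\varphi^2 + \norm{\sigma}_\varphi^2 \big), \label{es:one} \\
\int_Z (\lambda_{00}\varphi) |w|^2 e^\varphi &\leq C_1 \big( \norm{L_0 w}_\varphi^2 + \norm{w}_\varphi^2 \big) \label{es:zero}
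\end{align}
for all $\sigma, w \in C^\infty_0(Z)$. The formal adjoint is taken with respect to $\norm{\cdot}_\varphi$.
\end{lemma}

\begin{proof}
Since $\A$ is bounded we may take $\A = 0$. We may also take $\eps = 1$, because multiplying the fields by constants does not affect the argument. We drop the subscript $\varphi$. We have $L_k^* = -\bar L_k - \bar L_k\varphi$ modulo $\B$, and therefore
\[ [L_k^*,L_j] = \lambda_{jk}\varphi + \sum_l (\alpha_{jk}^l L_l - \beta_{jk}^l L_l^*) \quad \text{modulo } \B, \]
where the omitted functions do not depend on $\varphi$. For $c \in \B$ we also have
\begin{equation} \label{eq:parts}
\inner{cL_l w_1}{w_2} = \inner{c w_1}{L_l^* w_2} + O(\norm{w_1}\,\norm{w_2}).
\end{equation}
Put
\[ \mathcal{R}^2 = \norm{\sigma}^2 + \norm{D\sigma}^2 + \sum_{l \geq 0} \norm{L_l^*\sigma_0}^2 + \sum_{j \geq 1} \norm{L_0^*\sigma_j}^2. \]
We claim that for $j \geq 1$, up to errors of size $O(\mathcal{R}\norm{\sigma})$,
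\begin{align*}
\norm{L_j\sigma_0}^2 &= \norm{L_j^*\sigma_0}^2 + \inner{(\lambda_{jj}\varphi)\sigma_0}{\sigma_0}, \\
\norm{L_0\sigma_j}^2 &= \norm{L_0^*\sigma_j}^2 + \inner{(\lambda_{00}\varphi)\sigma_j}{\sigma_j}, \\
\inner{[L_0^*,L_j]\sigma_0}{\sigma_j} &= \inner{(\lambda_{j0}\varphi)\sigma_0}{\sigma_j}.
\end{align*}
The first identity follows from \eqref{eq:parts}. So does the second, since only $l = 0$ occurs in $[L_0,\bar L_0]$; this computation also proves \eqref{es:zero}. In the third, the terms containing $L_l^*\sigma_0$ are bounded directly. In those containing $L_l\sigma_0$, where $l \geq 1$, we substitute $L_l\sigma_0 = (D\sigma)_l + L_0\sigma_l$ and move $L_0$ onto $\sigma_j$ by \eqref{eq:parts}.

Expanding the squares and discarding $\norm{\sum_{j \geq 1} L_j^*\sigma_j}^2$, we find
\begin{multline*}
\norm{\PP^*\sigma}^2 + \norm{D\sigma}^2 \geq \norm{L_0^*\sigma_0}^2 \\
+ \sum_{j \geq 1} \Big( \norm{L_j\sigma_0}^2 + \norm{L_0\sigma_j}^2 - 2\re\inner{[L_0^*,L_j]\sigma_0}{\sigma_j} \Big).
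\end{multline*}
By the claim,
\[ \norm{\PP^*\sigma}^2 + 2\norm{D\sigma}^2 + \norm{\sigma}^2 \geq \int_Z Q_\varphi(\sigma)e^\varphi + \mathcal{R}^2 - C\mathcal{R}\norm{\sigma}, \]
and \eqref{es:one} follows.
\end{proof}

We will need two kinds of weights. The first is
\[ \varphi_0 = -\log|b| + |x|^2. \]
The second is $\Psi = |b|G + |b|^2$, where $G = G_1(x) + G_2(a,b/|b|)$ is a real function in $\B$ which satisfies in $Z$
\begin{equation} \label{eq:G}
\sum_{j,k} v_j \bar v_k \, \partial_{x_j}\partial_{x_k} G_1 \geq \tfrac12, \qquad |\nabla G_1| \leq 2, \qquad S^2 G_2 \geq -2|b|^2.
\end{equation}

\begin{lemma} \label{lem:weights} \sl
If $\eps$ and $\norm{\Gamma}$ are small enough, depending only on $n$ and $G$, then $Q_{\varphi_0}(\sigma) \geq |\sigma|^2/2$ and $Q_\Psi \geq 0$ in $Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:levi} we have $\lambda_{00}\varphi_0 = 1$,
\[ \lambda_{11}\varphi_0 = 2|v|^2 + O(\norm{\Gamma}), \qquad \lambda_{10}\varphi_0 = 2i\bar v \cdot x + O(\norm{\Gamma}), \]
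and the other coefficients are bounded. Since $|x| < r_0$ and $\big||v| - 1\big| < 2r_0$, the first assertion follows.

The function $\Psi_1 = |b|G$ satisfies $E\Psi_1 = \Psi_1$. Hence $\lambda_{10}\Psi_1 = L_1S\Psi_1 + 2H_b\Psi_1$ and $\sum_q b_q\partial_{b_j}\partial_{b_q}\Psi_1 = 0$. Using \eqref{eq:levi} and \eqref{eq:G} we obtain, for small $\norm{\Gamma}$,
\begin{gather*}
\lambda_{00}\Psi = 2|b|^2 + |b|S^2G_2 \geq |b|^2, \qquad \lambda_{11}\Psi \geq |b|/4, \\
|\lambda_{10}\Psi| \leq 2|b|\,|b \cdot \nabla G_1| + O(\norm{\Gamma}\,|b|^2) \leq 5|b|^2,
\end{gather*}
and $\lambda_{jj}\Psi = O(|b|)$, $\lambda_{j0}\Psi = O(|b|^2)$ for $j \geq 2$. With $s_0 = |b|^{1/2}|\sigma_0|$ and $s_j = |b|\,|\sigma_j|$ for $j \geq 1$, this gives
\[ Q_\Psi(\sigma) \geq \big(\tfrac14 - C\eps^2\big)s_0^2 + \sum_{j \geq 1} s_j^2 - 10|b|^{1/2}s_0s_1 - C\eps\sum_{j \geq 2} s_0s_j. \]
The right hand side is nonnegative for small $\eps$, because $|b|^{1/2} < 10^{-2}$.
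\end{proof}

The lemma applies in particular to $\Psi_0 = |b|(\varrho - r_0^2)$. From now on $\eps$ and $\norm{\Gamma}$ are so small that its conclusions hold for $\varphi_0$ and $\Psi_0$. The following existence result is the outcome of this section.

\begin{proposition} \label{prop:solve} \sl
Let $\psi \in C^\infty(Z)$ satisfy $0 \leq \psi \leq C(1 - \log|b|)$ and $Q_\psi \geq 0$. Let $\omega = (\omega_0,\dots,\omega_{n+1})$ vanish for $\varrho > 3r_0^2/4$, and assume that $|b|^{-k}\omega$ and $|b|^{-k}D\omega$ belong to $L^2(Z)$ for all $k$. If $D\omega = 0$ in $\{\psi > 0\}$, then there exists $w$ such that
\[ |b|^{-n}w \in L^2(Z), \qquad \PP w = \omega \ \text{ in } \{\psi > 0\}. \]
\end{proposition}

\begin{proof}
Fix $\tau_0 \geq \max(2n, 2C_1 + 2)$ and put $\phi_\tau = \tau_0\varphi_0 + \tau\psi$ for $\tau \geq 0$, so that $Q_{\phi_\tau}(\sigma) \geq (C_1 + 1)|\sigma|^2$. We claim that
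\begin{equation} \label{es:approx}
\inf_{w \in C^\infty_0(Z)} \norm{\omega - \PP w}_{\phi_\tau}^2 \leq 6C_1\norm{D\omega}_{\phi_\tau}^2.
\end{equation}
If $\zeta$ vanishes near $0$ and equals $1$ on $[1,\infty)$, the functions $L_j\zeta(|b|/s)$ are bounded uniformly in $s$. Thus $\zeta(|b|/s)\omega \to \omega$ as $s \to 0$ in the graph norm of $D$, and in proving \eqref{es:approx} we may assume that $\omega$ has compact support in $Z$.

The function $\varphi_1 = \varphi_0 - \log(-\Psi_0)$ tends to $+\infty$ at $\partial Z$, and $Q_{\varphi_1}(\sigma) \geq |\sigma|^2/2$ by \eqref{eq:chain}. Choose $k$ so that $\rho = k - \varphi_1$ is positive on $\supp\omega$. The set $Z' = \{\rho > 0\}$ is relatively compact in $Z$. On $Z'$ consider the weight $\varphi = \phi_\tau + \delta\rho^{-2}$, with $\delta > 0$ so small that $\delta\rho^{-2} \leq 1$ on $\supp\omega$. Then
\[ Q_\varphi(\sigma) \geq (C_1 + 1 + \delta\rho^{-3})|\sigma|^2. \]
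Let $\sigma$ be the component of $\omega$ orthogonal to $\PP C^\infty_0(Z')$ in $L^2(Z',e^\varphi)$. We have $\PP^*\sigma = 0$ and $D\sigma = D\omega$ in $Z'$ in the sense of distributions. Put $\eta_s = \min(1,\rho/s)$. By Friedrichs' lemma, \eqref{es:one} applies to the compactly supported tuple $(\eta_s - s')_+\sigma$ for $s' > 0$. Letting $s' \to 0$, and using that $|\nabla\eta_s| \leq C\eta_s/\rho$ where $\rho < s$, we get
\[ \int_{Z'} (1 + \delta\rho^{-3})|\eta_s\sigma|^2e^\varphi \leq 2C_1\norm{D\omega}_\varphi^2 + C'\int_{\{0 < \rho < s\}} \rho^{-2}|\eta_s\sigma|^2e^\varphi, \]
with $C'$ independent of $s$. The last integral is finite, and it is absorbed by the left hand side once $s < \delta/C'$. Letting $s \to 0$ gives $\norm{\sigma}_\varphi^2 \leq 2C_1\norm{D\omega}_\varphi^2$. Since $\varphi \geq \phi_\tau$ in $Z'$ and $\varphi \leq \phi_\tau + 1$ on $\supp\omega$, this proves \eqref{es:approx}.

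By hypothesis, the right hand side of \eqref{es:approx} does not depend on $\tau$. So there are $w_\tau \in C^\infty_0(Z)$ such that $\norm{\omega - \PP w_\tau}_{\phi_\tau}$ stays bounded as $\tau \to \infty$. In particular $\PP w_\tau \to \omega$ in $L^2_\mathrm{loc}(\{\psi > 0\})$, and $\norm{L_0w_\tau}_{\phi_0}$ is bounded. Since $\lambda_{00}\phi_0 = \tau_0$, estimate \eqref{es:zero} shows that $\norm{w_\tau}_{\phi_0}$ is bounded too. Any weak limit $w$ of the functions $w_\tau$ has the required properties.
\end{proof}

\section{Local unique continuation} \label{sec:local}

This section is devoted to the proof of the following principle.

\begin{proposition} \label{prop:local} \sl
Let $u$ solve \eqref{eq:transport} in a conic neighbourhood of $(x_0,v_0) \in SM^\mathrm{int}$. Let $r$ be a smooth real function near $x_0$ with
\[ r(x_0) = 0, \qquad dr(x_0) \neq 0, \qquad dr(v_0) = 0, \qquad \Hess r(v_0,v_0) < 0. \]
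If $u(x,v) = 0$ whenever $r(x) < 0$, then $u$ is a polynomial near $(x_0,v_0)$.
\end{proposition}

Take normal coordinates at $x_0$ in which $v_0 = e_1$ and $dr(0)$ is a positive multiple of $dx_2$. Then $\Gamma(0) = 0$, the curve $t \mapsto te_1$ is a geodesic, and near the origin
\[ \{ r \geq 0 \} \subset \{ x_2 \geq cx_1^2 - c^{-1}|x''|^2 \} \]
for some $c > 0$. Replace $(x_1,x_2,x'')$ by $(\delta x_1, c\delta^2x_2, c\delta x'')$, and likewise $v$. A linear change of coordinates preserves the form of \eqref{eq:transport}. This one multiplies the Christoffel symbols by factors that stay bounded as $\delta \to 0$, so $\norm{\Gamma} = O(\delta)$ because $\Gamma(0) = 0$. We may therefore assume that $\norm{\Gamma}$ is as small as we wish, that $u$ is defined for $|x| < 1$ and $v$ near $e_1$, and that $u$ vanishes unless $x$ belongs to
\[ K_0 = \{ x_2 \geq x_1^2 - |x''|^2 \}. \]
Being a polynomial in $v$, also $f$ vanishes for $x \notin K_0$.

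We will use almost analytic extensions given by Borel's formula
\begin{equation} \label{eq:borel}
\tilde u(x,a,b) = \sum_{k \geq 0} \frac{\zeta(R_kb)}{k!}(ib \cdot \partial_a)^ku(x,a),
\end{equation}
where now $\zeta \in C^\infty_0(\R^n)$ equals $1$ near $0$ and $R_k \to \infty$ fast enough. Put
\[ F = (0, f(x,a+ib), 0, \dots, 0), \]
so that $DF = 0$. The tuple $\PP\tilde u - F$ vanishes for $x \notin K_0$. It also vanishes to infinite order at $b = 0$, because $\partial_{\bar v}\tilde u$ does, and $P_1\tilde u - f$ is almost analytic and equal to zero at $b = 0$. Finally, fix a smooth convex function $\theta \geq 0$ on $\R$, with bounded derivative, that vanishes exactly on $(-\infty,0]$.

The first step is analyticity near the tangent direction.

\begin{lemma} \label{lem:analytic} \sl
There is a function $U(x,v)$, square integrable near $(0,e_1)$ in $\R^n \times \C^n$, such that $U(x,\cdot)$ is a holomorphic extension of $u(x,\cdot)$ for almost every $x$.
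\end{lemma}

\begin{proof}
We use Section \ref{sec:complex} with $e = e_1$. Take a bump function on the hypersurface $\{x_1 = 0\}$ of the $(x,a)$ space, centred at $(0,e_1)$, and transport it by the geodesic flow for times $|t| \leq 2r_0$. For $|x| \leq r_0$ we obtain a smooth function $h(x,a) \geq 0$ with $H_ah = 0$, which is positive on the orbit $(te_1,e_1)$ and supported in a tube around it that is as thin as we like. Define
\[ \Psi = \varphi_0 + \log h - C_0, \qquad \psi = \theta(\Psi), \]
with $\psi = 0$ where $h = 0$. Then $\psi \in C^\infty(Z)$, and $|b| < 2e^{-C_0}h$ in $\{\psi > 0\}$. All the functions $L_jh$ and $\bar L_jh$ belong to $|b|\B$. Hence in $\{\psi > 0\}$
\[ \lambda_{jk}\log h = O(|b|/h + |b|^2/h^2) = O(e^{-C_0}). \]
For large $C_0$, Lemma \ref{lem:weights} and \eqref{eq:chain} give $Q_\psi \geq 0$.

Let $\chi(x,a,b)$ be a smooth cutoff, supported where $\tilde u$ is defined and $\varrho < 3r_0^2/4$, and equal to $1$ near $\{(te_1,e_1,0) : |t| \leq r_0/2\}$. Set $\omega = \chi(\PP\tilde u - F)$. Note that $te_1 \notin K_0$ for $t \neq 0$. So if the tube is thin and $C_0$ is large, then near each point of $\{\psi > 0\}$ we have either $\chi = 1$ or $\omega = 0$. In both cases $D\omega = 0$ there.

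Let $w$ be given by Proposition \ref{prop:solve} and put $U = \tilde u - w$. Near $(0,e_1,0)$ we have $\partial_{\bar v}U = 0$ for $b \neq 0$. Since $|b|^{-1}w \in L^2$, cutting off at $|b| \sim s$ and letting $s \to 0$ shows that this equation also holds across $b = 0$. Thus $U(x,\cdot)$ is holomorphic for almost every $x$. For almost every $x$, moreover, $w(x,\cdot)$ is continuous and $|b|^{-n}w(x,\cdot) \in L^2$, which forces $w = 0$ at $b = 0$.
\end{proof}

By homogeneity, the formula $U_i(x,v) = v_1^{m_i}U_i(x,v/v_1)$ extends $U$ to a complex cone $\{|v'| < c'|v_1|\}$. The same formula extends $u$, as a smooth solution, to both halves of the corresponding real cone. Set
\[ R = r_0^2/25, \qquad \mathcal{C} = \{ v \in \C^n : |v'| < (4/R)|v_1| \}. \]
We rescale once more, replacing $(x_1,x_2,x'')$ by $(\delta x_1,\delta^2x_2,\kappa\delta x'')$ with $0 < \delta \ll \kappa \ll 1$. This keeps the supports over $K_0$, makes $\norm{\Gamma}$ arbitrarily small and widens the cone. Thus we may assume that $U$ is defined for $|x| < 1$ and $v \in \mathcal{C}$, that its supremum over any compact subset of $\mathcal{C}$ is square integrable in $x$, and that $U = u$ on $\mathcal{C} \cap \R^n$. The cone $\mathcal{C}$ is connected. By analytic continuation, $U = 0$ for $x \notin K_0$, and $\PP U = F$ in the sense of distributions.

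The second step fills in the directions outside $\mathcal{C}$ along complex lines.

\begin{lemma} \label{lem:lines} \sl
For almost every $(x,\alpha,\beta) \in \R^n \times e_1^\perp \times e_1^\perp$ near $(0,e_2,0)$, the function
\begin{equation} \label{eq:line}
z \mapsto U(x,\alpha + z(e_1 + \beta)), \qquad z \in \C, \ |z| > R,
\end{equation}
extends to an entire function.
\end{lemma}

\begin{proof}
We now use Section \ref{sec:complex} with $e = e_2$. Let $(x,a)$ be real and close to the set $\{|x| \leq r_0, \ |a - e_2| \leq r_0\}$, and consider the geodesic with these initial data for times $-3r_0 \leq t \leq 0$. As $\norm{\Gamma}$ is small, the function $x_2 - x_1^2 + |x''|^2$ has derivative at least $1/2$ along it, so the geodesic lies outside $K_0$ at $t = -3r_0$. Integrating \eqref{eq:transport} from there with zero data defines a smooth function $u^\sharp(x,a)$, which satisfies the equation and vanishes for $x \notin K_0$. If $|a_1| > R/2$, the velocity remains in $\mathcal{C}$ along the segment, and hence $u^\sharp = u$.

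Let $\tilde u^\sharp$ be given by \eqref{eq:borel}. Let $\vartheta(v_1)$ be a smooth function equal to $1$ for $|v_1| \leq 2R/3$ and to $0$ for $|v_1| \geq R$. In $Z$ define $\hat u = \vartheta\tilde u^\sharp + (1 - \vartheta)U$ and
\[ \omega^0 = \PP\hat u - F = \vartheta(\PP\tilde u^\sharp - F) + [\PP,\vartheta](\tilde u^\sharp - U). \]
Where $|a_1| > R/2$, the functions $\tilde u^\sharp$ and $U$ have the same Taylor series in $b$ at $b = 0$. It follows that $|b|^{-k}\omega^0 \in L^2(Z)$ for all $k$. Moreover $D\omega^0 = 0$, and $\omega^0$ is supported in $\{x \in K_0, \ |v_1| \leq R\}$.

Take $\Psi = |b|G + |b|^2$ and $\psi = \theta(\Psi)$, with
\[ G = R - x_2 - 2|x''|^2 + \tfrac12|x|^2 - |a' - e_2|^2 - |b'|^2/|b|^2. \]
This function satisfies \eqref{eq:G}, so $Q_\psi \geq 0$ for small $\eps$ and $\norm{\Gamma}$. We claim that
\begin{equation} \label{eq:small}
\varrho < r_0^2/2 \quad \text{in } \supp\omega^0 \cap \{\psi > 0\}.
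\end{equation}
For $x \in K_0$, the quantity $T = x_2 + 2|x''|^2$ satisfies $T \geq x_1^2 + |x''|^2$ and $T \geq |x_2|$. Hence $|x|^2 \leq (1 + r_0)T$ and $T - |x|^2/2 \geq |x|^2/3$. On the set in \eqref{eq:small} we therefore have
\[ |x|^2/3 + |a' - e_2|^2 + |b'|^2/|b|^2 < R + |b| < 1/2. \]
This gives first $|b| \leq 2|b_1| \leq 2R$, and then $\varrho \leq 9R + R^2 + 2R < r_0^2/2$, as claimed.

Let $\omega = \chi(\varrho)\omega^0$, where $\chi(\varrho) = 1$ for $\varrho \leq r_0^2/2$ and $\chi(\varrho) = 0$ for $\varrho \geq 3r_0^2/4$. By \eqref{eq:small}, $\omega = \omega^0$ in $\{\psi > 0\}$, and Proposition \ref{prop:solve} provides $w$ such that $\hat u - w$ is holomorphic in $v$ in this set. Now write $v = \alpha + z(e_1 + \beta)$. For $\im z \neq 0$ this is a change of variables with Jacobian $|\im z|^{n-1}$. The set $\{\psi > 0\}$ contains all points with $(x,\alpha,\beta)$ near $(0,e_2,0)$, $|z| < 2R$ and $\im z \neq 0$. By Fubini's theorem, for almost every $(x,\alpha,\beta)$ the function $\hat u - w$ is holomorphic in $z$ in the two half discs, and $|\im z|^{-1}w$ is square integrable in $z$. As in Lemma \ref{lem:analytic}, it is then holomorphic in the disc $|z| < 2R$ and equal to $u^\sharp$ for real $z$. It agrees with \eqref{eq:line} for $R < z < 2R$, and hence in the annulus $R < |z| < 2R$.
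\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
By homogeneity, the $i$-th component of \eqref{eq:line} is $O(|z|^{m_i})$ at infinity. Let $k \geq 1$ exceed all the $m_i$. By Liouville's theorem the $k$-th derivative of \eqref{eq:line} vanishes. Evaluating it at $z = 1$ gives
\[ ((e_1 + \beta) \cdot \partial_v)^ku(x,v) = 0 \quad \text{at } v = e_1 + \alpha + \beta, \]
and by continuity this holds for all $(x,\alpha,\beta)$ near $(0,e_2,0)$. Here $\beta$ and $\alpha + \beta$ vary independently and $u$ is homogeneous, so all $v$-derivatives of order $k$ of $u$ vanish near $(0,e_1 + e_2)$. By analytic continuation in $\mathcal{C}$ they vanish near $(0,e_1)$ as well.
\end{proof}

\section{Propagation through conjugate points} \label{sec:global}

In this section we carry the local result through the space of geodesics. Let $N$ be any compact Riemannian manifold with boundary and let $\OO \subset \G(N)$ be open and connected. Let $u$ solve \eqref{eq:transport} on the cone over the points $(\gamma,t)$ with $\gamma \in \OO$. We assume that $u(\gamma,t) = 0$ for $t$ near $0$ and near $\tau(\gamma)$, locally uniformly in $\gamma$. We also fix a closed set $K \subset N$ such that $u$ vanishes over $N \setminus K$. Let $\U$ be the set of $\gamma \in \OO$ such that $u$ is a polynomial near $(\gamma,t)$ for every $t$. This set is open.

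\begin{proposition} \label{prop:global} \sl
Suppose that $\U$ is neither empty nor equal to $\OO$. Then there are $x \in K$, a unit vector $\nu \in T_xN$ and a nonempty open set of unit vectors $v \perp \nu$ for which $J_{v,\nu}$ has a second zero at a point of $K$.
\end{proposition}

A \emph{contact} will be a pair $(\gamma,h)$, where $\gamma \in \OO \setminus \U$ and $h$ is a smooth real function near $\gamma$ in $\G(N)$ such that
\[ h(\gamma) = 0, \qquad dh(\gamma) \neq 0, \qquad \{h < 0\} \subset \U. \]
Under the assumption of the proposition contacts exist: in a chart around a boundary point of $\U$, enlarge a small ball contained in $\U$ until it touches the complement. Below, $|\beta - \gamma|$ denotes the distance between two geodesics in a fixed chart.

Tangent vectors to $\G(N)$ at $\gamma$ are normal Jacobi fields $Y$, and there is a unique normal Jacobi field $J \not\equiv 0$ such that
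\begin{equation} \label{eq:dual}
dh(Y) = \inner{J}{Y'} - \inner{J'}{Y}.
\end{equation}
We call it the Jacobi field of the contact. If $h$ is regarded as a function on $SN$ which is constant along the flow, its vertical and horizontal gradients at $(\gamma,t)$ are $J(t)$ and $-J'(t)$.

A time $t$ is \emph{removable} for the contact if there is a polynomial solution $p_t$ near $\gamma(t)$ such that $u = p_t$ in $\{h < 0\}$ near $(\gamma,t)$. Otherwise $t$ is \emph{essential}. By Lemma \ref{lem:poly}(a) the germ of $p_t$ is unique, and it serves for all nearby times too. By Lemma \ref{lem:poly}(b), adding $C|\cdot - \gamma|^2$ to $h$, with $C \geq 0$, does not change the set of essential times.

\begin{lemma} \label{lem:contact} \sl
Let $(\gamma,h)$ be a contact with Jacobi field $J$.

(a) If $t$ is essential, then $J(t) = 0$ and $\gamma(t) \in K$.

(b) Let $J(t_1) = 0$. After adding to $h$ a large multiple of $|\cdot - \gamma|^2$, there are a function $r$ and a polynomial $p$ near $\gamma(t_1)$ with the following properties. The function $r$ satisfies the four conditions in Proposition \ref{prop:local} at $(\gamma,t_1)$, and $p$ is a solution over $\{r < 0\}$. Near $(\gamma,t_1)$ we have $r(x) \leq h(x,v)$, and $u = p$ where $h < 0$.

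(c) There are at least two essential times.
\end{lemma}

\begin{proof}
Given a smooth unit vector field $V$ with values in the domain of $u$, define a polynomial $p^V$ by
\[ p^V_i(x,v) = \frac{1}{m_i!}\frac{d^{m_i}}{ds^{m_i}}u_i(x,V(x) + sv)\Big|_{s = 0}, \]
with $p^V_i = 0$ if $m_i < 0$. If $u$ is a polynomial near each point of a connected open subset of $S_xN$ containing $V(x)$, then $u = p^V$ on this subset.

(a) If $\gamma(t) \notin K$ we can take $p_t = 0$. If $J(t) \neq 0$, the restriction of $h$ to the fibres has no critical points near $(\gamma,t)$. So in a suitable neighbourhood of $(\gamma,t)$ the set $\{h < 0\}$ has connected fibres and a smooth section $V$ near $\gamma(t)$. Then $u = p^V$ in this set. The identity $(X + \A)p^V = f$ is polynomial in $v$ and holds for an open set of $v$ over each $x$ near $\gamma(t)$. Thus it holds for all $v$, and $t$ is removable.

(b) The restriction of $h$ to the fibre over $\gamma(t_1)$ has a critical point at $\dot\gamma(t_1)$. This fibre is immersed in $\G(N)$, so after the modification the Hessian at this point is positive definite. For $x$ near $\gamma(t_1)$, the function $h(x,\cdot)$ is then strictly convex in a fixed coordinate ball of directions. It attains its minimum there at a point $V(x)$ which depends smoothly on $x$. Put $r(x) = h(x,V(x))$ and $p = p^V$. We have $\nabla r(\gamma(t_1)) = -J'(t_1)$, which is nonzero and normal to $\gamma$. The function $h(\gamma(t),\cdot)$ vanishes at $\dot\gamma(t)$ and has gradient $J(t)$ there. Therefore
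\[ r(\gamma(t)) \leq -c|J(t)|^2 \leq -c'(t - t_1)^2, \]
and so $\Hess r(\dot\gamma,\dot\gamma) < 0$ at $t_1$. Over $\{r < 0\}$ the fibres of $\{h < 0\}$ are convex and contain $V(x)$, and we conclude as in (a).

(c) Suppose that there is at most one essential time. Consider the removable times $t$ such that $u = p_t$ in a full neighbourhood of $(\gamma,t)$. They form an open and closed subset of the set of removable times, because $u - p_t$ solves a homogeneous ordinary differential equation along geodesics. This subset contains the times near $0$ and near $\tau(\gamma)$, so it contains all the removable times. If no time is essential, we get $\gamma \in \U$, a contradiction.

Assume then that $t_1$ is the only essential time, and take $r$ and $p$ from (b). For small $\delta > 0$ the points $\gamma(t_1 \pm \delta)$ lie in $\{r < 0\}$. Thus $p_{t_1 \pm \delta} = p$, and $u = p$ in full neighbourhoods of $(\gamma,t_1 \pm \delta)$. For $\beta$ near $\gamma$, the function $r(\beta(t))$ is concave on $[t_1 - \delta, t_1 + \delta]$. So any time at which it is negative is joined to an endpoint by an interval on which it is negative. It follows that $u - p$ vanishes over $\{r < 0\}$ near $(\gamma,t_1)$. Since $u - p$ solves an equation of the form \eqref{eq:transport}, Proposition \ref{prop:local} shows that $u$ is a polynomial near $(\gamma,t_1)$. Again $\gamma \in \U$, a contradiction.
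\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:global}]
By Lemma \ref{lem:contact}(a), each contact has finitely many essential times. Choose a contact $(\gamma,h)$ for which their number $k \geq 2$ is minimal, and denote them by $t_1,\dots,t_k$. Let $r$ and $p$ be given by Lemma \ref{lem:contact}(b) at $t_1$, and put $x = \gamma(t_1)$ and $\nu = \nabla r(x)/|\nabla r(x)|$. Fix a small compact interval $I$ around $t_1$. By strict concavity, the function
\[ h^*(\beta) = \max_{t \in I} r(\beta(t)) \]
is smooth near $\gamma$. We have $h^* \leq h$ with equality at $\gamma$, so $dh^*(\gamma) = dh(\gamma)$. Choose $C > 0$ and a small closed ball $B$ centred at $\gamma$ such that, in $B$, the function $h^* + C|\cdot - \gamma|^2$ is convex and
\begin{equation} \label{eq:barrier}
h^* + C|\cdot - \gamma|^2 \geq h + |\cdot - \gamma|^2.
\end{equation}
We take $B$ and $I$ so small that the conclusions of Lemma \ref{lem:contact}(b) hold in $B \times I$.

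Let $v \perp \nu$ be a unit vector close to $\dot\gamma(t_1)$, and write $(x,v) = (\gamma_v,t_v)$ with $\gamma_v \in B$ and $t_v \in I$. The function
\[ h_v = h^* + C|\cdot - \gamma_v|^2 \]
is convex in $B$. Since $r(\gamma_v(t))$ has its maximum at $t_v$, we have
\begin{equation} \label{eq:hv}
h_v(\gamma_v) = 0, \qquad dh_v(\gamma_v)(Y) = \inner{\nabla r(x)}{Y(t_v)}.
\end{equation}
Let $\mu$ be the minimum of $h_v$ on the compact set $B \setminus \U$, attained at $\beta_v$. On this set $h \geq 0$, so \eqref{eq:barrier} shows that $\mu \to 0$ and $\beta_v \to \gamma$ as $v \to \dot\gamma(t_1)$. Thus $(\beta_v,h_v - \mu)$ is a contact, and its Jacobi field tends to $J$. We will prove that $\beta_v = \gamma_v$ for $v$ close enough to $\dot\gamma(t_1)$.

Consider the convex open subset of $\U$ given by
\[ \Omega_v = \{ \beta \in B^\mathrm{int} : h_v(\beta) < \min(\mu,0) \}. \]
Any fixed ball centred at $\gamma$ contains a point where the left hand side of \eqref{eq:barrier} is negative. Hence it meets $\Omega_v \cap \{h < 0\}$ for $v$ close enough. The geodesics in $\Omega_v$ lie in $\{r < 0\}$ for $t \in I$, so Lemma \ref{lem:poly}(b) gives
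\begin{equation} \label{eq:up}
u = p \quad \text{in } \Omega_v \times I.
\end{equation}

We first check that $\mu \leq 0$. Otherwise $\gamma_v \in \U$, so near $(x,v)$ the function $u$ equals a polynomial solution $q$, which is defined over a neighbourhood of $x$. By \eqref{eq:hv}, $\gamma_v$ would lie in the closure of $\Omega_v$. Then \eqref{eq:up} and Lemma \ref{lem:poly}(a) give $p = q$ over $\{r < 0\}$ near $x$. Hence $u = q$ in $\{h < 0\}$ near $(\gamma,t_1)$, and $t_1$ would be removable. So $\mu \leq 0$, and $\Omega_v$ is the negative side of the new contact.

Next we locate the essential times of the new contact. Let $t$ be removable for $(\gamma,h)$. Take an open ball $B'$ centred at $\gamma$ and an open interval $I' \ni t$ such that $p_t$ is defined along $B' \times I'$ and $u = p_t$ in $(B' \cap \{h < 0\}) \times I'$. For $v$ close enough we have $\beta_v \in B'$, and Lemma \ref{lem:poly}(b) gives $u = p_t$ in $(B' \cap \Omega_v) \times I'$. So all the times in $I'$ are removable for the new contact. By compactness, its essential times lie in arbitrarily small neighbourhoods of $t_1,\dots,t_k$. Since $J'(t_i) \neq 0$, its Jacobi field has at most one zero in each of these neighbourhoods. By the minimality of $k$, there is exactly one essential time near each $t_i$.

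If $\beta_v \neq \gamma_v$, then $h^*(\beta_v) < \mu \leq 0$. In that case $p$ is a solution near $\beta_v(t)$ for all $t \in I$, and by \eqref{eq:up} there is no essential time near $t_1$. This contradiction shows that $\beta_v = \gamma_v$. By \eqref{eq:dual} and \eqref{eq:hv}, the Jacobi field of the new contact is then a nonzero multiple of $J_{v,\nu}(\cdot - t_v)$. By Lemma \ref{lem:contact}(a) it vanishes at the essential time near $t_2$, at a point of $K$. This holds for all unit vectors $v \perp \nu$ near $\dot\gamma(t_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:inj}]
Let $u$ be the smooth solution of \eqref{eq:system} that vanishes over $\partial M$, and let $p$ be as in Proposition \ref{prop:boundary}. Extend $u - p$ by zero to the larger manifold $N$ described in the introduction. It solves an equation of the form \eqref{eq:transport} in $TN \setminus 0$. We apply Proposition \ref{prop:global} with $K = M$ and $\OO = \G(N)$. This set is connected, being a continuous image of $SN^\mathrm{int}$, and $\U$ contains the short geodesics that miss $M$. Geodesic segments between points of $M$ stay in $M$, and $M$ has no focusing fans, so $\U = \OO$. As $T_xM \setminus 0$ is connected, $u$ is a polynomial. Its restriction $u^1 + u^2$ to $SM$ is the required function of degree $m-1$.
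\end{proof}

\begin{proof}[Proof of Theorem \ref{th:supp}]
Solve $(X + A + \Phi)u = f$ along the geodesics in $\OO$ and along their reversals, with zero initial data. The solution is smooth, and by hypothesis it vanishes near both ends. Pass to \eqref{eq:system} with $m = 0$. All the degrees $m_i$ are negative, so the only polynomial is zero. A geodesic that misses $\supp f$ belongs to $\U$. Proposition \ref{prop:global}, with $K = N = M$, gives $\U = \OO$. Hence $u = 0$, and $f$ vanishes near every geodesic in $\OO$.
\end{proof}

The usual pseudo-linearization, as in \cite{PSU12}, \cite{PSUZ}, now solves the nonlinear problem for the scattering data $C_{A,\Phi}(\gamma) = \W(\gamma,\tau(\gamma))$.

\begin{corollary} \label{cor:nonab} \sl
Let $(M,g)$ be as in Theorem \ref{th:inj}. If $C_{A_1,\Phi_1} = C_{A_2,\Phi_2}$, then there is a smooth map $U : M \to GL(\ell,\C)$, equal to $\mathrm{Id}$ on $\partial M$, such that $A_2 = U^{-1}dU + U^{-1}A_1U$ and $\Phi_2 = U^{-1}\Phi_1U$.
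\end{corollary}

\begin{proof}
The invertible matrix $U = \W_1^{-1}\W_2$ equals $\mathrm{Id}$ at both ends of each geodesic and satisfies
\[ XU + (A_1 + \Phi_1)U - U(A_2 + \Phi_2) = 0. \]
Thus $U - \mathrm{Id}$ solves a transport equation for a connection and a Higgs field acting on $\C^{\ell \times \ell}$, with a source of degree $1$ whose transform vanishes. By Theorem \ref{th:inj} and uniqueness along geodesics, $U$ is a smooth function of $x$ alone. The odd and even parts of the equation are the two identities in the statement.
\end{proof}

\section{Generic metrics} \label{sec:generic}

In this section we prove Theorem \ref{th:gen}. Being non-trapping with strictly convex boundary is an open condition. We work near one such metric and extend all nearby metrics to $N$ by a continuous linear extension operator. The idea is to replace a focusing fan by a condition on a finite jet, and to count dimensions.

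Put $k = 4n$. Let $\mathcal{E}$ be the manifold of tuples $(x,v,w,\nu,T)$ such that $v,w,\nu \in T_xN$ are orthonormal, $T$ is a real polynomial of degree at most $k$ with $T(0) > 0$, and $\gamma_{x,v}([0,T(0)]) \subset N^\mathrm{int}$. Write
\[ v_\theta = v\cos\theta + w\sin\theta, \qquad \gamma_\theta = \gamma_{x,v_\theta}, \qquad J_\theta = J_{v_\theta,\nu}. \]
Let $\mathcal{F}_g(x,v,w,\nu,T)$ be the $k$-jet at $\theta = 0$ of $\theta \mapsto J_\theta(T(\theta))$. Since $J_\theta$ is normal to $\gamma_\theta$, this is a section of a vector bundle over $\mathcal{E}$ of rank $(n-1)(k+1)$. For $n \geq 3$,
\begin{equation} \label{eq:count}
\dim\mathcal{E} = 4n - 6 + (k+1) < (n-1)(k+1).
\end{equation}
Let $\Sigma_g$ be the set of zeros of $\mathcal{F}_g$ for which $\gamma_{x,v}([0,T(0)]) \subset M$. Theorem \ref{th:gen} follows from the next two lemmas.

\begin{lemma} \label{lem:open} \sl
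The set $\Sigma_g$ is compact and depends upper semicontinuously on $g$. In particular, $\Sigma_g = \emptyset$ is an open condition. It implies that $(M,g)$ has no focusing fans.
\end{lemma}

\begin{proof}
If $J_0(t_0) = 0$, then $J_0'(t_0) \neq 0$. In a local frame, the component of $J_\theta(t)$ along $J_0'(t_0)$ therefore vanishes, near $(0,t_0)$, exactly on a smooth curve $t = t(\theta)$. At a zero of $\mathcal{F}_g$ with $T(0) = t_0$, the polynomial $T$ must be the Taylor polynomial of $t(\theta)$, so it depends continuously on $(g,x,v,w,\nu,t_0)$. Conjugate times in $M$ are bounded from above and away from zero, locally uniformly in $g$. This gives compactness and semicontinuity.

Suppose that $v$ is an interior point of the set of refocusing directions for $(x,\nu)$, and pick a unit vector $w \perp v,\nu$. There are $0 \neq \theta_j \to 0$ and $t_j \to t_0 \neq 0$ with $J_{\theta_j}(t_j) = 0$. Changing the signs of $v$ and $w$ if necessary, we have $t_0 > 0$. Then $t_j = t(\theta_j)$ for large $j$, so $J_\theta(t(\theta))$ vanishes to infinite order at $\theta = 0$. Hence $\Sigma_g \neq \emptyset$.
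\end{proof}

\begin{lemma} \sl
The metrics with $\Sigma_g = \emptyset$ are dense.
\end{lemma}

\begin{proof}
We use conformal perturbations $e^{2sh}g$, and identify their orthonormal frames with those of $g$ by scaling. We claim that at each point of $\Sigma_g$ the derivatives $\partial_s\mathcal{F}_{e^{2sh}g}|_{s=0}$, with $h \in C^\infty(N)$, span the fibre.

Write $\gamma = \gamma_0$, $J = J_0$, $t_0 = T(0)$ and $V = \partial_\theta\gamma_\theta|_{\theta=0} = J_{v,w}$. The geodesic $\gamma$ is not closed, so it has finitely many self-intersections on $[0,t_0]$. Choose an open interval $I \subset (0,t_0)$ that avoids them and on which $J$ and $V$ have no zeros. Let $0 \leq j \leq k$, and let $h$ be supported near a point of $\gamma(I)$ and vanish to order $j+2$ on $\gamma$. The Hamiltonian of the geodesic flow changes by $-sh|\xi|^2 + O(s^2)$. Along $\gamma_\theta$ we have $h = O(\theta^{j+2})$, $\nabla h = O(\theta^{j+1})$ and
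\[ \nabla^2h = \frac{\theta^j}{j!}\nabla^{j+2}h(V,\dots,V,\cdot,\cdot) + O(\theta^{j+1}). \]
So the variation of $\gamma_\theta$ is $O(\theta^{j+1})$, while the variation of $J_\theta(T(\theta))$ is $\theta^jY(t_0) + O(\theta^{j+1})$, where
\[ Y'' + \mathrm{Rm}(Y,\dot\gamma)\dot\gamma = \frac{1}{j!}\nabla^{j+2}h(V,\dots,V,J,\cdot), \qquad Y(0) = Y'(0) = 0, \]
and $\mathrm{Rm}$ is the curvature tensor. Suppose that a vector $\eta \perp \dot\gamma(t_0)$ is orthogonal to $Y(t_0)$ for all such $h$. Let $Y_1$ be the Jacobi field with $Y_1(t_0) = 0$ and $Y_1'(t_0) = \eta$. Integration by parts gives
\[ \int_I \nabla^{j+2}h(V,\dots,V,J,Y_1) \, \dd t = 0. \]
On the normal bundle of $\gamma|_I$, the tensor $\nabla^{j+2}h$ can be any symmetric tensor with small support. Hence the symmetric product of $V,\dots,V,J,Y_1$ vanishes on $I$. Thus $Y_1 = 0$ on $I$, and $\eta = 0$. We have shown that the coefficient of $\theta^j$ can be varied arbitrarily while the lower ones stay fixed, which proves the claim.

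Since $\Sigma_g$ is compact, there are finitely many functions $h_1,\dots,h_L$ with the following property. If $g_s = \exp(2\sum s_ih_i)g$, then $(s,z) \mapsto \mathcal{F}_{g_s}(z)$ is transversal to the zero section for small $s \in \R^L$ and $z$ in a neighbourhood $\mathcal{V}$ of $\Sigma_g$. By \eqref{eq:count} its zero set is a manifold of dimension less than $L$, whose projection to $\R^L$ has measure zero. By Lemma \ref{lem:open} we have $\Sigma_{g_s} \subset \mathcal{V}$ for small $s$. Hence $\Sigma_{g_s} = \emptyset$ for almost every small $s$.
\end{proof}

\section{Stability estimates} \label{sec:stability}

It remains to prove Theorem \ref{th:stab}. In the presence of conjugate points the normal operator is no longer pseudodifferential \cite{SU12}, \cite{HU}. We restore this property by inserting a microlocal cutoff on the side of the data, which keeps only Jacobi fields with a single zero in $M$.

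For $\chi \in C^\infty_0(SN^\mathrm{int};\C^{\ell \times \ell})$ write
\[ I^\chi f(\gamma) = \int \chi(\gamma,t)f(\gamma(t)) \, \dd t. \]
We identify $T^*_\gamma\G(N)$ with the space of normal Jacobi fields through \eqref{eq:dual}. If the support of $\chi$ is small, $I^\chi$ is a double fibration transform satisfying the Bolker condition. We use the following standard consequences, see \cite[Chapter VI]{GS}, \cite{Gu} and \cite{HU}.
\begin{enumerate}
\item[(i)] $I^\chi$ is a Fourier integral operator. Its wave front relation consists of pairs $((\gamma,J),(\gamma(t),-J'(t)))$ with $J \not\equiv 0$, $J(t) = 0$ and $(\gamma,t) \in \supp\chi$.
\item[(ii)] $I^\chi$ and its adjoint map $H^s$ to $H^{s+1/2}$ for every $s$, with bounds controlled by finitely many derivatives of $\chi$.
\item[(iii)] If $B$ is a scalar pseudodifferential operator of order $0$ on $\G(N)$, then $(I^\chi)^*BI^\chi$ is pseudodifferential of order $-1$. Its principal symbol at $(x,\nu)$ is the integral over the unit vectors $v \perp \nu$, against a positive density, of $\chi^*\chi(x,v)$ times the principal symbol of $B$ at $(\gamma_{x,v},-J_{v,\nu})$.
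\end{enumerate}
A partition of unity and (ii) give the upper bound in Theorem \ref{th:stab}. They also show that $I_{A,\Phi}$ depends continuously on $(A,\Phi)$ in operator norm. It is therefore enough to prove the lower bound for a fixed pair.

Let $x \in M$ and let $\nu \in T_xN$ be a unit vector. The fan at $(x,\nu)$ is not focusing, so there is $v \perp \nu$ such that $J_{v,\nu}$ has no zero in $M$ other than the one at time $0$. Let $\chi$ be a scalar cutoff with small support, equal to $1$ near $(x,v)$. By compactness, there are a conic neighbourhood of $(\gamma_{x,v},-J_{v,\nu})$ in $T^*\G(N)$ and a neighbourhood of $M$ with this property: a Jacobi field in the former can vanish over the latter only at points outside $\supp(1 - \chi)$. Choose $B$ microlocally supported in this conic neighbourhood, with a nonnegative principal symbol that is positive at $(\gamma_{x,v},-J_{v,\nu})$. By (i), on distributions supported in $M$ we have
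\[ (I^{\chi\W})^*BI_{A,\Phi} = (I^{\chi\W})^*BI^{\chi\W} \]
modulo a smoothing operator. By (iii) and the invertibility of $\W$, the operator on the right has a nonnegative principal symbol, which is positive definite at $(x,\nu)$.

A finite sum of such operators is elliptic of order $-1$ in a neighbourhood of $M$. Applying a parametrix and using (ii), we obtain
\begin{equation} \label{es:fredholm}
\norm{f}_{H^s(N)} \lesssim \norm{I_{A,\Phi}f}_{H^{s+1/2}(\G(N))} + \norm{f}_{H^{s-1}(N)}
\end{equation}
for $f$ supported in $M$. We also see that any such $f$ with $I_{A,\Phi}f = 0$ is smooth, and then $f = 0$ by Theorem \ref{th:inj}.

Suppose finally that the lower bound fails. Then there are $f_j$ supported in $M$ with $\norm{f_j}_{H^s} = 1$ and $I_{A,\Phi}f_j \to 0$ in $H^{s+1/2}$. A subsequence converges in $H^{s-1}$, and by \eqref{es:fredholm} it converges in $H^s$. Its limit is a nonzero element of the kernel, which is impossible. The proof of Theorem \ref{th:stab} is complete.

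\end{document}
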